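\documentclass{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Norm}{Norm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Hurwitz correspondences]{Hurwitz correspondences: contraction of heights and strict decrease of dynamical degrees}
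\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Thurston map determines a Hurwitz correspondence on the moduli space of its post-critical set. Ramadas proved that the dynamical degrees of this correspondence do not increase, and that they strictly decrease when some critical point is periodic. We prove that they decrease by a definite factor for every Thurston map whose orbifold is not $(2,2,2,2)$. For that orbifold the conclusion is false.

The theorem follows from an inequality valid on every algebraic curve in moduli space: its degree shrinks exponentially along every branch of iterated pullback. As an application, we show that pullback also contracts Weil heights. Hence the periodic points of all periods have bounded height, and algebraic points of bounded degree have a finite attractor.
\end{abstract}

\maketitle

\section*{Prologue}
Thurston's pullback map on Teichm\"uller space~\cite{DH} lies above a multivalued algebraic self-map of moduli space, the \emph{Hurwitz correspondence}~\cite{Koch}. Its periodic points are the post-critical sets of the rational maps obtained by composing twists of the given Thurston map. The first invariants of such a system are its dynamical degrees. Whether one of them strictly dominates the others is a basic question, since equidistribution theorems such as those of~\cite{DS} start from that hypothesis.

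Ramadas~\cite{Ram18,Ram20} showed that the dynamical degrees of a Hurwitz correspondence form a non-increasing sequence. She obtained a strict decrease from any periodic critical point. This leaves the maps all of whose critical points are strictly preperiodic, among them all post-critically finite rational maps whose Julia set is the sphere. To our knowledge their case has been open as soon as there are five post-critical points. The difficulty is that pullback is only a weak contraction, and can be arbitrarily close to an isometry near the boundary of moduli space.

Bartholdi, Dudko and Pilgrim~\cite{BDP} overcame a difficulty of this kind for loops in a one-dimensional moduli space. They study \emph{tight} sequences, along which almost no length is lost. These have bounded complexity in the cusps, and a loss that is linear in time then beats an error that does not depend on time. We carry this scheme over from loops to algebraic curves, in any dimension, and use it to settle the remaining case.

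\section{Introduction}
Let $f\colon S^2\to S^2$ be a \emph{Thurston map}: an orientation-preserving branched covering of degree $d\ge2$ with finite post-critical set $P$. We assume $n\coloneqq\#P\ge4$, and write $\cM$ for the moduli space of injections $P\to\IP^1$, of dimension $m\coloneqq n-3$. The Hurwitz correspondence of $f$ is a pair of morphisms
\[\phi,\rho\colon W\rightrightarrows\cM,\]
in which $\phi$ is a finite covering. A point of $W$ is a rational map that is a twist of $f$, and $\phi,\rho$ record the marked points in its target and in its source; see \S\ref{sec:corr}.

The $k$th \emph{dynamical degree} $\Theta_k$, for $0\le k\le m$, is the growth rate of the degree of a general $k$-dimensional subvariety under iteration of $\rho\circ\phi^{-1}$. Thus $\Theta_0=\deg\phi$. Since $\rho$ need not be dominant~\cite{BEKP}, some $\Theta_k$ may vanish. We call $f$ a \emph{$(2,2,2,2)$-map} if its orbifold has that signature.

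\begin{mainthm}[Strict decrease of dynamical degrees]\label{thm:degrees}
There is $\theta<1$, depending only on $d$ and $n$, such that, unless $f$ is a $(2,2,2,2)$-map,
\[\Theta_{k+1}\le\theta\,\Theta_k\qquad\text{for all }0\le k<m.\]
If $f$ is a $(2,2,2,2)$-map, then $\Theta_1=\Theta_0$.
\end{mainthm}

\subsection{Application to arithmetic}
A \emph{chain} of length $N$ is a sequence $\tau_0,\dots,\tau_N\in\cM$ together with rational maps $g_j$ from $\tau_j$ to $\tau_{j-1}$ that have the same branching data as $f$. Every backward orbit of the correspondence is a chain. For $\tau\in\cM(\overline\Q)$, let $h(\tau)$ be the sum of the logarithmic Weil heights of its cross-ratios.

\begin{maincor}[Contraction of heights]\label{cor:heights}
Assume that $f$ is not a $(2,2,2,2)$-map. There are constants $C$ and $\theta<1$, depending only on $d$ and $n$, such that every chain over $\overline\Q$ satisfies
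\[h(\tau_N)\le C\theta^N h(\tau_0)+C.\]
In particular:
\begin{enumerate}
\item every periodic point of the correspondence, of any period, is algebraic and has height at most $C$;
\item for every $D$ there is a finite subset of $\cM$ that contains all sufficiently late terms of degree at most $D$ in any backward orbit of an algebraic point.
\end{enumerate}
\end{maincor}

\subsection*{Remarks}
\begin{enumerate}
\item The inequality of~\cite{Ram20} is $\Theta_k\ge\pi\,\Theta_{k+1}$, where $\pi$ is the largest geometric mean of the local degrees of $f$ along a cycle in $P$. One has $\pi=1$ exactly when no critical point is periodic. For $\pi>1$ we use her argument, in the form given in \S\ref{ss:periodic}.

\item For $n=4$, Theorem~\ref{thm:degrees} reduces to the inequality $\deg\rho<\deg\phi$. This follows from an area argument of Parry, recorded in~\cite[\S2.3]{BDP}.

\item Iterates of a correspondence may be reducible, and dynamical degrees of correspondences need not be log-concave~\cite{Truong}. So $\Theta_1<\Theta_0$ would not formally imply the other inequalities. We prove all of them, on each irreducible component of each iterate.

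\item Post-critically finite rational maps of a fixed degree have bounded height, flexible Latt\`es maps aside~\cite{BIJL}; Ingram~\cite{Ingram} strengthened this to a comparison of the critical height with a moduli height. The constants there depend on the degree. A point of period $N$ gives a map of degree $d^N$, so these results do not yield Corollary~\ref{cor:heights}.

\item For a constant chain, Theorem~\ref{thm:curves} below says that post-critically finite maps do not move in algebraic families. That special case is classical~\cite{DH,McM}; see~\cite{JX} for a proof using non-archimedean dynamics.

\item From~\cite{BDP} we take the plan of the proof, not the theorems. The other tools also have a history. Weights of total mass $2$ and their flat differentials appear in~\cite{DM}. Energies and heights of measures on Berkovich trees are from~\cite{BR,FRL}, and Lemma~\ref{lem:heights}(4) is a geometric form of a formula in~\cite{PST}. Detecting parabolic orbifolds through a coboundary equation goes back to Zdunik~\cite{Zdunik}.

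\item We do not determine the best $\theta$, and we give no explicit value for the additive constant in Corollary~\ref{cor:heights}.
\end{enumerate}

\subsection{Outline of the proof of Theorem~\ref{thm:degrees}}
Let $K$ be the function field of a smooth complex projective curve $B$. For $\tau\in\cM(K)$, let $h(\tau)$ be the sum of the degrees of its cross-ratios, viewed as functions on $B$. Both results above are deduced from the following.

\begin{mainthm}\label{thm:curves}
Assume that $f$ is not a $(2,2,2,2)$-map. There are constants $C$ and $\theta<1$, depending only on $d$ and $n$, such that for every $B$ and every chain over $K=\C(B)$,
\[h(\tau_N)\le C\theta^N h(\tau_0).\]
\end{mainthm}

Suppose that no critical point is periodic. The branching of $f$ then determines weights on $P$, and hence a flat differential $\omega_j$ on each sphere of the chain. Its size defines a height $\lambda_j$ comparable to $h(\tau_j)$. By a maximum principle, $\lambda_{j+1}\le\lambda_j$. This is our weak contraction.

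Consider a chain that is \emph{tight}, in that it is long and $\lambda_N$ is close to $\lambda_0$. Each point $v\in B$ carries a tree, which describes how the spheres degenerate at $v$. We choose a central point of this tree and pull it back along the chain. The quotient $g_j^*\omega_{j-1}/\omega_j$ is a rational function of a fixed degree $e$, and $e\ge1$ precisely because $f$ is not a $(2,2,2,2)$-map. Tightness forces the preimages of the central point to gather near $e$ points determined by this function (Lemma~\ref{lem:tight}).

So at each $v$ the complexity is bounded, and it can increase fewer than $e$ times. At all other steps the preimages draw together. Over $L$ steps, their diameters therefore add up to a quantity that is essentially independent of $L$ (Lemma~\ref{lem:split}). On the other hand, at \emph{each} step the sum of these diameters over $v$ essentially bounds the height from above. For $N=J+L$ we arrive at
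\begin{equation}\label{eq:key}
(L+1)\lambda_N\le C\lambda_0+C_L\big(\lambda_0-\lambda_N+d^{-J}\lambda_0\big).
\end{equation}
As in~\cite{BDP}, everything rests on the left-hand side being linear in $L$ while the constant $C$ does not depend on $L$. Choosing first $L$ and then $J$ shows that tight chains do not exist.

\subsection{Table of contents}
\begin{itemize}
\item[\S\ref{sec:corr}] defines chains, heights and dynamical degrees.
\item[\S\ref{sec:cusps}] collects the geometry of trees and the intersection theory that we need.
\item[\S\ref{sec:flat}] constructs the flat differentials and the height $\lambda$.
\item[\S\ref{sec:proof}] proves Theorem~\ref{thm:curves}.
\item[\S\ref{sec:appl}] deduces Theorem~\ref{thm:degrees} and Corollary~\ref{cor:heights}.
\end{itemize}

\subsection{Conventions and notation}
\begin{itemize}
\item The letter $C$ denotes positive constants that depend only on the branching data of $f$ and may change from line to line. Constants $C_L$ may also depend on $L$. For given $d$ and $n$ there are finitely many branching data.
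\item We write $\deg_x f$ for a local degree, $[\zeta]$ for a Dirac mass, and $\log_+$ for $\max(\log,0)$.
\item We replace $K$ by a finite extension whenever convenient. This multiplies all heights by the same number and does not affect our inequalities. In particular, the finitely many points of $\IP^1$ that occur in an argument are taken to be $K$-rational.
\end{itemize}

\section{Thurston maps and Hurwitz correspondences}\label{sec:corr}

\subsection{Chains}
A \emph{configuration} is an injection $\tau\colon P\to\IP^1$, up to M\"obius transformations. A \emph{step} from $\tau'$ to $\tau$ is a rational map $g$ of degree $d$ such that, for every $p\in P$:
\begin{enumerate}
\item $g(\tau'(p))=\tau(f(p))$, and $g$ has local degree $\deg_pf$ at $\tau'(p)$;
\item the local degrees of $g$ over $\tau(p)$ are those of $f$ over $p$.
\end{enumerate}
By the Riemann--Hurwitz formula, all critical values of $g$ lie in $\tau(P)$.

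After normalizing three points of each configuration, the steps form a variety $\cW$ over $\Q$. The morphism $\phi=\tau$ is a finite unramified covering $\cW\to\cM$, and we put $\rho=\tau'$. The Hurwitz correspondence of $f$ is the connected component $W$ of $\cW$ determined by $f$; see~\cite{Koch,Ram20}.

A \emph{chain} of length $N$ is a sequence of steps
\[\tau_0\xleftarrow{\;g_1\;}\tau_1\xleftarrow{\;g_2\;}\cdots\xleftarrow{\;g_N\;}\tau_N.\]
Chains form a variety $\cW^{(N)}$, on which $\tau_0$ is a finite unramified covering of $\cM$. The $N$th iterate of the correspondence is the subvariety $W^{(N)}$ of chains all of whose steps lie in $W$. A \emph{periodic point} is the configuration $\tau_0$ of such a chain with $N\geq1$ and $\tau_N=\tau_0$.

\subsection{Heights and degrees}\label{ss:degrees}
Taking one cross-ratio for each four-element subset of $P$ embeds $\cM$ in a product of projective lines. Let $\overline\cM$ be the closure of the image, and let $A$ be the restriction to it of $\mathcal O(1,\dots,1)$. The height $h$ of the introduction is the height attached to $A$. Over $\C(B)$ it equals $\deg\tau^*A$.

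For each component $Z$ of $W^{(N)}$, choose a smooth compactification $\overline Z$ on which $\tau_0$ and $\tau_N$ extend to morphisms to $\overline\cM$. Then
\[\deg_k(N)\coloneqq\sum_Z\,(\tau_0^*A)^{m-k}\cdot(\tau_N^*A)^k,\qquad\Theta_k\coloneqq\limsup_{N\to\infty}\deg_k(N)^{1/N}.\]
These are the dynamical degrees of~\cite{Ram20}. We will not need that the limit exists.

\section{Geometry at the cusps}\label{sec:cusps}
In this section $K=\C(B)$. Each $v\in B$ gives an absolute value $|x|_v=\exp(-\ord_vx)$, and $\sum_v\log|x|_v=0$ for $x\in K^*$.

\subsection{Trees}
Let $\IH_v$ be the tree of closed discs of positive radius in the completed algebraic closure of $K_v$. Nested discs of radii $s<t$ are at distance $\varrho=\log(t/s)$. This tree sits in the Berkovich line~\cite{BR}, and the points of $\IP^1(K)$ are among its ends. The unit disc is denoted $o$. An \emph{open disc}, or \emph{direction} at $\zeta\in\IH_v$, is a component of the complement of $\zeta$ in the Berkovich line. For distinct $x,y\in\IP^1(K)$, we write $(x|y)_\zeta$ for the distance from $\zeta$ to the geodesic joining $x$ and $y$.

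Each $\zeta$ defines an absolute value $|R|_\zeta$ on rational functions. For an $\ell$-differential $\omega=R(z)\,dz^\ell$, put $|\omega|_\zeta=|R|_\zeta\cdot(\text{radius of }\zeta)^\ell$. This does not depend on the coordinate. If $\omega$ has divisor $-\ell\sum r_x\,x$, then $\frac1\ell\log|\omega|_\zeta$ is piecewise linear in $\zeta$, and its slope in a direction $S$ is
\begin{equation}\label{eq:slope}
\sum_{x\in S}r_x-1.
\end{equation}

A non-constant $g\in K(z)$ acts on $\IH_v$, and each point has $\deg g$ preimages, counted with multiplicity. We use the following standard facts; see~\cite[Chapters 2 and 9]{BR}.
\begin{enumerate}
\item[(T1)] The map $g$ is piecewise linear on arcs, with slopes between $1$ and $\deg g$, and every arc starting at $g(\zeta)$ lifts to an arc starting at $\zeta$. So $g$ is $(\deg g)$-Lipschitz, and the fibres over $a$ and $b$ are at Hausdorff distance at most $\varrho(a,b)$.
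\item[(T2)] For a rational function $R$, the sum of $\log|R|_{\zeta'}$ over the preimages $\zeta'$ of $\zeta$, with multiplicity, is $\log|\Norm_gR|_\zeta$.
\item[(T3)] $|g^*\omega|_\zeta=|\omega|_{g(\zeta)}$.
\item[(T4)] Let $S$ be an open disc and $c\in S$ a point of $\IP^1$. If $S-\{c\}$ contains no critical value, then each component of $g^{-1}(S)$ is an open disc containing exactly one preimage of $c$.
\end{enumerate}
The last two hold because the residue field has characteristic zero. For (T3), choose coordinates in which $\zeta=g(\zeta)=o$; the reduction of $g$ is then non-constant, so it has non-zero derivative. For (T4), applying (T3) and~\eqref{eq:slope} to $dz$ shows that a component of degree $q$ with $s$ boundary points contains $q+s-2$ critical points. It also contains $q-t$ of them, where $t\ge1$ is its number of preimages of $c$. Hence $s=t=1$.

\subsection{Energy}
All measures on $\IH_v$ will be finitely supported, with rational weights, on discs whose radius lies in the value group. For a signed measure $\sigma$ of total mass zero, let
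\[\|\sigma\|^2\coloneqq\int\sigma(S_\zeta)^2\,d\varrho(\zeta).\]
The integral is over the convex hull of $\supp\sigma$, and $S_\zeta$ is either side of a generic point $\zeta$ of that hull. This is a Hilbert norm, and $\|[a]-[b]\|^2=\varrho(a,b)$.

\begin{lem}[Quantization]\label{lem:quant}
Let $\alpha,\beta$ be probability measures on $\IH_v$ with weights in $\frac1q\Z$. Then every atom of $\alpha$ lies within distance $q^2\|\alpha-\beta\|^2$ of an atom of $\beta$.
\end{lem}
\begin{proof}
Let $a$ be an atom of $\alpha$ at distance $s$ from $\supp\beta$. For $0<t<s$, the ball of radius $t$ about $a$ has positive $(\alpha-\beta)$-mass. So some branch leaving this ball has non-zero mass, necessarily at least $1/q$ in absolute value. Integrating over $t$ gives $\|\alpha-\beta\|^2\ge s/q^2$.
\end{proof}

\subsection{Heights attached to measures}
An \emph{adelic measure} is a family $\mu=(\mu_v)_{v\in B}$ of probability measures with $\mu_v=[o]$ for all but finitely many $v$. It is an \emph{adelic point} if each $\mu_v$ is a Dirac mass. We write $\|\mu-\nu\|^2=\sum_v\|\mu_v-\nu_v\|^2$, and we denote by $g^\sharp\mu=g^*\mu/\deg g$ the normalized pullback.

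\begin{lem}\label{lem:heights}
To each adelic measure $\mu$ one can attach a function $h_\mu\colon\IP^1(K)\to\Q$ so that the following hold.
\begin{enumerate}
\item $h_{g^\sharp\mu}(x)=h_\mu(g(x))/\deg g$, and $\|g^\sharp\mu_v-g^\sharp\nu_v\|^2=\|\mu_v-\nu_v\|^2/\deg g$ for each $v$.
\item $h_o(x)$ is the degree of the function $x$. For any adelic point $\zeta$, any $x\ne y$, and any $\omega$ with divisor $-\ell\sum r_x\,x$,
\[h_\zeta(x)+h_\zeta(y)=\sum_v(x|y)_{\zeta_v},\qquad\sum_xr_xh_\zeta(x)=-\frac1\ell\sum_v\log|\omega|_{\zeta_v}.\]
\item $|h_\mu(x)-h_\nu(x)|\le\sum_v\diam(\supp\mu_v\cup\supp\nu_v)$.
\item If $w\in K(z)$ has degree $e\ge1$ and $\nu=w^\sharp[o]$, then
\[\frac e2\,\|\mu-\nu\|^2=\sum_v\int\log_+|w|\,d\mu_v+\sum_{w(x)=\infty}h_\mu(x),\]
where the poles are counted with multiplicity.
\end{enumerate}
\end{lem}
\begin{proof}
After extending $K$, the finitely many measures under consideration are carried by a regular model of $\IP^1_K$ over $B$ with reduced fibres. The components $E$ of the fibre over $v$ are points of $\IH_v$, and components that meet are at distance $1$. Let $F$ be the class of a fibre.

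There is a unique rational numerical class $\cD_\mu$ with $\cD_\mu\cdot E=\mu_v(E)$ for all $E$ and with $\cD_\mu^2=0$. Indeed the first condition determines it up to a multiple of $F$, and the second fixes the multiple. This class is compatible with pullback to larger models. We put $h_\mu(x)=\cD_\mu\cdot\overline x$, where $\overline x$ is the section given by $x$.

The difference $\cD_\mu-\cD_\nu$ is the class of a vertical divisor $V=\sum u(E)E$. Along an edge of the dual tree over $v$, the slope of $u$ is, up to sign, the $(\mu_v-\nu_v)$-mass of one side. So the part of $V$ over $v$ has self-intersection $-\|\mu_v-\nu_v\|^2$, and
\begin{equation}\label{eq:hodge}
2\,\cD_\mu\cdot\cD_\nu=\|\mu-\nu\|^2.
\end{equation}

(1) The map $g$ extends to a morphism between suitable models. The class $g^*\cD_\mu$ has square zero, and its degrees on vertical components are given by $g^*\mu$. So it equals $(\deg g)\cD_{g^\sharp\mu}$. Now apply the projection formula to $\overline x$, and to the part of $V$ over $v$.

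(2) The class $\cD_o$ is that of a constant section of $\IP^1\times B$. In general, $\cD_\zeta$ lives on the $\IP^1$-bundle whose fibres are the $\zeta_v$. On it, $\overline x\equiv\cD_\zeta+h_\zeta(x)F$. The first formula computes $\overline x\cdot\overline y$ in two ways. The relative canonical class has square zero and degree $-2$ on $F$, so it is $-2\cD_\zeta$. Hence
\[-2\ell\,\cD_\zeta\equiv\operatorname{div}\omega\equiv-\ell\sum_xr_x\overline x-\sum_v\log|\omega|_{\zeta_v}\,F.\]
Intersecting with $\cD_\zeta$ gives the second formula.

(3) The slopes of $u$ are at most $1$ in absolute value, and they vanish outside the hull of the supports. So the oscillation of $u$ over $v$ is at most the stated diameter. Also
\[0=\cD_\mu^2-\cD_\nu^2=\sum_v\int u\,d(\mu_v+\nu_v).\]
If $\overline x$ meets the component $E_v$ over $v$, then
\[h_\mu(x)-h_\nu(x)=\sum_v\Big(u(E_v)-\frac12\int u\,d(\mu_v+\nu_v)\Big),\]
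and each term is bounded by the oscillation.

(4) On a model where $w$ is a morphism to $\IP^1\times B$, the polar divisor of $w$ has class $e\cD_\nu$, as in (1). This divisor is $\sum_{w(x)=\infty}\overline x+\sum_E\log_+|w|_E\,E$. Intersect it with $\cD_\mu$ and use~\eqref{eq:hodge}.
\end{proof}

\section{Flat differentials from correspondences}\label{sec:flat}
In this section $f$ has no periodic critical point and is not a $(2,2,2,2)$-map.

\subsection{Weights}
For $p\in P$, let $\beta_p=d-\#f^{-1}(p)$ be the total ramification over $p$. Viewing $\beta$ as a measure on $P$, we put
\[r\coloneqq\sum_{i\ge0}d^{-i-1}f_*^i\beta.\]
This is the unique solution of the linear system
\begin{equation}\label{eq:weights}
d\,r_p=\beta_p+\sum_{q\in P,\ f(q)=p}r_q,
\end{equation}
so it is rational. We set $r_x=0$ for $x\notin P$.

\begin{lem}\label{lem:weights}
We have $0<r_p<1$ for all $p\in P$, and $\sum r_p=2$.
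\end{lem}
\begin{proof}
Every point of $P$ lies on the orbit of a critical value, so $r_p>0$. Since $\beta$ has mass $2d-2$, the mass of $r$ is $2$. The sum of the first $j$ terms of the series is the ramification of $f^j$ divided by $d^j$; at $p$ it equals $1-\#f^{-j}(p)/d^j$. An orbit meets each critical point at most once, so the local degrees of all iterates are bounded by some $C$. Hence $r_p\le1-1/C$.
\end{proof}

Fix $\ell\geq1$ with all $\ell r_p$ integral. For a configuration $\tau$ over $K$, let $\omega$ be an $\ell$-differential with divisor $-\ell\sum r_p\,\tau(p)$. It is unique up to a factor in $K^*$.

\subsection{The height $\lambda$}
Let $T_v\subset\IH_v$ be the convex hull of the branch points of the tree spanned by $\tau(P)$. It is a compact tree, equal to $\{o\}$ for almost all $v$. Each component of its complement is an open disc containing at most one point of $\tau(P)$.

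Put $U_v(\zeta)=\frac1\ell\log|\omega|_\zeta$. By~\eqref{eq:slope}, this function is linear on the edges of $T_v$. As one moves away from $T_v$, it decreases at rate at least $1-\max r_p>0$. So it attains its maximum at a branch point, and the \emph{deficiency} $\Phi_v\coloneqq\max U_v-U_v$ satisfies
\begin{equation}\label{eq:coercive}
\varrho(\zeta,T_v)\le C\,\Phi_v(\zeta).
\end{equation}
An adelic point $\zeta$ is \emph{central} if each $\zeta_v$ is a branch point at which $U_v$ is maximal. We define
\[\lambda(\tau)\coloneqq-\sum_v\max U_v.\]
By the product formula this does not depend on the choice of $\omega$. By Lemma~\ref{lem:heights}(2),
\begin{equation}\label{eq:min}
\lambda(\tau)\le\sum_pr_p\,h_\zeta(\tau(p))\quad\text{for every adelic point $\zeta$,}
\end{equation}
with equality if $\zeta$ is central.

\begin{lem}\label{lem:lambda}
We have $C^{-1}h(\tau)\le\lambda(\tau)\le Ch(\tau)$ and $\sum_v\diam T_v\le C\lambda(\tau)$. If $\zeta$ is central, then $|h_\zeta(\tau(p))|\le C\lambda(\tau)$ for all $p\in P$.
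\end{lem}
\begin{proof}
By Lemma~\ref{lem:weights}, $r$ lies in the relative interior of the polytope $\{x\in[0,1]^P:\sum x_p=2\}$. The vertices of this polytope are the indicator vectors of pairs. So there are $t_{pq}=t_{qp}>0$ with $r_p=\sum_{q\ne p}t_{pq}$.

Let $\zeta$ be central, and put
\[c_{pq}=h_\zeta(\tau(p))+h_\zeta(\tau(q))=\sum_v(\tau(p)|\tau(q))_{\zeta_v}\ge0.\]
Then $\lambda(\tau)=\sum_{\{p,q\}}t_{pq}c_{pq}$, so each $c_{pq}$ is at most $C\lambda(\tau)$. The bound on $h_\zeta$ follows from $2h_\zeta(\tau(p))=c_{pq}+c_{ps}-c_{qs}$.

The distance from $\zeta_v$ to any branch point equals $(\tau(p)|\tau(q))_{\zeta_v}$ for some pair $p,q$. This bounds $\sum_v\diam T_v$. A cross-ratio $\chi$ of $\tau$ satisfies $\log_+|\chi|_v\le\diam T_v$, so $h(\tau)\le C\lambda(\tau)$.

Finally, put three marked points at $0,1,\infty$ and take $\zeta=o$ in~\eqref{eq:min}. The other marked points are then cross-ratios, so $\lambda(\tau)\le Ch(\tau)$.
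\end{proof}

\subsection{Basic contraction estimate}
Let $g$ be a step from $\tau'$ to $\tau$. We use primes for the objects attached to $\tau'$, and consider the rational function
\[w\coloneqq g^*\omega/\omega'.\]

\begin{lem}[Weak contraction]\label{lem:basic}
The zeros and poles of $w$ lie in $g^{-1}(\tau(P))$. Its degree $e$ depends only on the branching data, and $e\ge1$. After rescaling $\omega'$, we have for all $v$ and all $\zeta\in\IH_v$
\[U_v(\zeta)=\int U'_v\,d(g^\sharp[\zeta]),\qquad\log_+|w|_\zeta\le\ell\,\Phi'_v(\zeta).\]
In particular, $\lambda(\tau')\le\lambda(\tau)$.
\end{lem}
\begin{proof}
The function $w$ has no zero or pole outside $g^{-1}(\tau(P))$. At the point corresponding to $x\in f^{-1}(P)$, its order is
\begin{equation}\label{eq:order}
\ell\big(\deg_xf\cdot(1-r_{f(x)})-(1-r_x)\big).
\end{equation}
This proves the first two claims.

Suppose $e=0$. Then $1-r_x=\deg_xf\cdot(1-r_{f(x)})$ for all $x\in S^2$. Every $p\in P$ has an iterated preimage outside $P$, so $1/(1-r_p)$ is an integer. Since $r_p>0$, this gives $r_p\ge\frac12$. As $\sum r_p=2$ and $n\ge4$, we get $n=4$ and $r_p=\frac12$ for all $p$. The relation then says that $f$ is a $(2,2,2,2)$-map, which we have excluded.

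By~\eqref{eq:weights}, the orders~\eqref{eq:order} add up to zero over each fibre of $f$. So $\Norm_gw$ is a constant in $K^*$, and by rescaling $\omega'$ we make it $1$. By (T3),
\[\tfrac1\ell\log|w|_{\zeta'}=U_v(g(\zeta'))-U'_v(\zeta').\]
Summing over the preimages $\zeta'$ of $\zeta$ and using (T2) gives the mean value formula. It implies $\max U_v\le\max U_v'$, hence $\lambda(\tau')\le\lambda(\tau)$. It also shows that the right-hand side of the last display is at most $\Phi'_v(\zeta')$.
\end{proof}

\section{Proof of Theorem~\ref{thm:curves}}\label{sec:proof}

\subsection{Periodic critical points}\label{ss:periodic}
We first treat the case covered by~\cite{Ram20}. Given $p\in P$ and $\tau$, choose a coordinate with $\tau(p)=\infty$. Let $R_v$ be the radius of the smallest closed disc containing the other marked points, and put $\kappa_p(\tau)=\sum_v\log R_v$. This is the degree of the map from $B$ to projective space given by the differences of those points. Cross-ratios are products of ratios of such differences, and conversely. So $\kappa_p$ is comparable to $h$.

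Let $g$ be a step from $\tau'$ to $\tau$. Normalize $\tau'(p)=\infty=\tau(f(p))$, so that $g(z)\sim az^q$ at infinity with $q=\deg_pf$. Let $S$ be the open disc about $\infty$ complementary to the disc of radius $R_v$ for $\tau$. By (T4), the component $S'$ of $g^{-1}(S)$ containing $\infty$ is an open disc in which $\infty$ is the only pole. Its complement therefore has radius $(R_v/|a|_v)^{1/q}$. This complement contains all the finite points of $\tau'(P)$, because their images are either $\infty$ or outside $S$. By the product formula,
\[\kappa_p(\tau')\le\kappa_{f(p)}(\tau)/\deg_pf.\]
Iterating along a cycle that contains a critical point proves Theorem~\ref{thm:curves} in this case.

From now on $f$ has no periodic critical point, so that \S\ref{sec:flat} applies.

\subsection{Tight chains}
Fix integers $J,L\ge1$ and a chain of length $N=J+L$ over $K$. Normalize $\omega_1,\omega_2,\dots$ successively as in Lemma~\ref{lem:basic}. We index by $j$ the objects attached to $\tau_j$, and put $w_j=g_j^*\omega_{j-1}/\omega_j$. We have $\lambda_0\ge\lambda_1\ge\dots\ge\lambda_N\ge0$.

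\begin{defn}
The \emph{slack} of the chain is
\[\epsilon\coloneqq\lambda_0-\lambda_N+d^{-J}\lambda_0\le2\lambda_0.\]
\end{defn}
A chain is tight, in the sense of the introduction, when its slack is small compared with $\lambda_0$. The estimates below hold for all chains.

Let $\zeta$ be a central adelic point for $\tau_0$. On the $j$th sphere we compare two adelic measures,
\[\mu_j\coloneqq(g_1\circ\dots\circ g_j)^\sharp[\zeta]\qquad\text{and}\qquad\nu_j\coloneqq w_j^\sharp[o].\]
The first may have $d^j$ atoms at each $v$. The second has at most $e$ atoms, and its weights lie in $\frac1e\Z$.

\begin{lem}[Bounded complexity]\label{lem:tight}
For $J\le j\le N$ we have
\[\sum_v\int\Phi_{j,v}\,d\mu_{j,v}\le\epsilon\qquad\text{and}\qquad\|\mu_j-\nu_j\|^2\le C\epsilon.\]
\end{lem}
\begin{proof}
Iterating the mean value formula of Lemma~\ref{lem:basic} gives $\int U_{j,v}\,d\mu_{j,v}=\max U_{0,v}$. So the first sum equals $\lambda_0-\lambda_j$, which is at most $\epsilon$. By the same lemma,
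\[\sum_v\int\log_+|w_j|\,d\mu_{j,v}\le\ell\epsilon.\]
If $x$ is a pole of $w_j$, then $g_1\circ\dots\circ g_j(x)$ lies in $\tau_0(P)$. By Lemma~\ref{lem:heights}(1) and Lemma~\ref{lem:lambda}, we get $h_{\mu_j}(x)\le Cd^{-j}\lambda_0\le C\epsilon$. Now apply Lemma~\ref{lem:heights}(4).
\end{proof}

We next follow the atoms of $\nu_J$ through the last $L$ steps. For $0\le i\le L$, put
\[G_i\coloneqq g_{J+1}\circ\dots\circ g_{J+i},\qquad\alpha_i\coloneqq G_i^\sharp\nu_J,\qquad Y_{i,v}\coloneqq\supp\alpha_{i,v}.\]
Here $G_0$ is the identity, so $Y_{i,v}=G_i^{-1}(Y_{0,v})$.

\begin{lem}\label{lem:bdelta}
Let $b_v=\diam(T_{J,v}\cup Y_{0,v})$.
\begin{enumerate}
\item We have $\sum_vb_v\le C\lambda_0$, and $h_{\nu_J}(\tau_J(p))\le C\lambda_0$ for all $p\in P$.
\item There are numbers $\delta_v\geq0$ with $\sum_v\delta_v\le C_L\epsilon$ such that each $Y_{i,v}$ is covered by $e$ closed balls of radius $\delta_v$.
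\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\xi$ be a central adelic point for $\tau_J$. By convexity of the squared norm and~\eqref{eq:coercive},
\[\|\mu_{J,v}-[\xi_v]\|^2\le\int\varrho(\cdot,\xi_v)\,d\mu_{J,v}\le\diam T_{J,v}+C\int\Phi_{J,v}\,d\mu_{J,v}.\]
By Lemmas~\ref{lem:lambda} and~\ref{lem:tight}, the sum over $v$ is at most $C\lambda_0$. Since $\|\mu_J-\nu_J\|^2\le C\lambda_0$ as well, we get $\|\nu_J-[\xi]\|^2\le C\lambda_0$.

By Lemma~\ref{lem:quant}, every point of $Y_{0,v}$ is within $e^2\|\nu_{J,v}-[\xi_v]\|^2$ of $\xi_v$. This gives the bound on $\sum b_v$. Lemma~\ref{lem:heights}(3) then gives $h_{\nu_J}\le h_\xi+\sum b_v$, and Lemma~\ref{lem:lambda} bounds $h_\xi$ at the marked points.

(2) We have $\mu_{J+i}=G_i^\sharp\mu_J$. So by Lemma~\ref{lem:heights}(1) and Lemma~\ref{lem:tight},
\[\|\alpha_i-\nu_{J+i}\|\le d^{-i/2}\|\nu_J-\mu_J\|+\|\mu_{J+i}-\nu_{J+i}\|\le C\epsilon^{1/2}.\]
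Both $\alpha_i$ and $\nu_{J+i}$ have weights in $\frac1{ed^L}\Z$. By Lemma~\ref{lem:quant}, we may take
\[\delta_v=(ed^L)^2\sum_{i=0}^L\|\alpha_{i,v}-\nu_{J+i,v}\|^2,\]
with balls centred at the atoms of $\nu_{J+i,v}$.
\end{proof}

\subsection{How fibres split under lifting}
The next estimate takes place at a single $v$, which we drop from the notation. Its main feature is that the coefficient of $b$ does not depend on $L$.

\begin{lem}\label{lem:split}
We have $\displaystyle\sum_{i=0}^L\diam Y_i\le12e^2\,b+C_L\,\delta$.
\end{lem}
\begin{proof}
We first bound each term. Let $T$ be the convex hull of $T_J\cup Y_0$, which has diameter $b$. Each component of its complement is an open disc containing at most one point of $\tau_J(P)$, hence at most one critical value of $G_i$. By (T4), the complement of $G_i^{-1}(T)$ is a disjoint union of open discs, so $G_i^{-1}(T)$ is connected. By (T1), each of its points is within $b$ of $Y_i$. This connected set contains $Y_i$ and is covered by $e$ balls of radius $b+\delta$. Therefore
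\begin{equation}\label{eq:crude}
\diam Y_i\le2e(b+\delta).
\end{equation}

We now count the steps at which a fibre splits. Put $t_i=2d^{L-i}\delta$. Let $n_i$ be the largest size of a subset of $Y_i$ whose mutual distances exceed $t_i$. As $t_i\ge2\delta$, we have $1\le n_i\le e$.

Take such a subset $X$ of size $n_i$, and choose one preimage under $g=g_{J+i+1}$ of each of its points. Since $g$ is $d$-Lipschitz, the mutual distances of these preimages exceed $t_{i+1}$. So $n_{i+1}\ge n_i$. Moreover, the inequality is strict if the fibre over some point of $X$ has diameter greater than $t_{i+1}$. There are thus fewer than $e$ indices $i$ with $n_{i+1}>n_i$.

Suppose that $n_{i+1}=n_i$. By maximality, every point of $Y_i$ is within $t_i$ of $X$. By (T1), every fibre over $Y_i$ then has diameter at most $t_{i+1}+2t_i\le s$, where $s\coloneqq6d^L\delta$. If $y'\in Y_{i+1}$ lies over $y$, it follows by convexity that $\|[y']-g^\sharp[y]\|\le s^{1/2}$. For two points $y',z'$ lying over $y,z$, Lemma~\ref{lem:heights}(1) gives
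\[\varrho(y',z')^{1/2}=\|[y']-[z']\|\le\big(\varrho(y,z)/d\big)^{1/2}+2s^{1/2}.\]
Using $(x_1+x_2)^2\le\frac32x_1^2+3x_2^2$ and $d\ge2$, we obtain
\[\diam Y_{i+1}\le\tfrac34\diam Y_i+12s.\]

Add these inequalities, using~\eqref{eq:crude} instead at the indices where $n_{i+1}>n_i$. Since $\diam Y_0\le b$, the result is
\[\tfrac14\sum_{i=0}^L\diam Y_i\le b+12Ls+2e^2(b+\delta).\qedhere\]
\end{proof}

\subsection{Conclusion of the proof}
Fix $0\le i\le L$, and choose an adelic point $y$ with $y_v\in Y_{i,v}$ for all $v$. By Lemma~\ref{lem:heights}(3), Lemma~\ref{lem:heights}(1) and Lemma~\ref{lem:bdelta}(1), for every $p\in P$ we have
\begin{align*}
h_y(\tau_{J+i}(p))&\le h_{\alpha_i}(\tau_{J+i}(p))+\sum_v\diam Y_{i,v}\\
&=d^{-i}h_{\nu_J}\big(\tau_J(f^i(p))\big)+\sum_v\diam Y_{i,v}\\
&\le Cd^{-i}\lambda_0+\sum_v\diam Y_{i,v}.
\end{align*}
Then~\eqref{eq:min} yields
\[\lambda_N\le\lambda_{J+i}\le Cd^{-i}\lambda_0+2\sum_v\diam Y_{i,v}.\]
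We sum over $i$ and apply Lemmas~\ref{lem:split} and~\ref{lem:bdelta}. This gives~\eqref{eq:key}, namely
\[(L+1)\lambda_N\le C_0\lambda_0+C_L\big(\lambda_0-\lambda_N+d^{-J}\lambda_0\big),\]
where $C_0$ depends on neither $L$ nor $J$, and $C_L$ does not depend on $J$.

Choose $L$ with $L+1\ge4C_0$, and then $J$ with $C_Ld^{-J}\le C_0$. For the resulting length $N=J+L$, every chain satisfies
\[\lambda_N\le\frac{2C_0+C_L}{4C_0+C_L}\,\lambda_0.\]
Cut an arbitrary chain into blocks of this length, and use Lemma~\ref{lem:basic} on the remainder. Then $\lambda$ decays exponentially, and so does $h$ by Lemma~\ref{lem:lambda}. This proves Theorem~\ref{thm:curves}.\qed

\section{From curves to degrees and heights}\label{sec:appl}

\subsection{Proof of Theorem~\ref{thm:degrees}}
Suppose that $f$ is not a $(2,2,2,2)$-map. Let $Z$ be a component of $W^{(N)}$. The line bundles $\cA=\tau_0^*A$ and $\cB=\tau_N^*A$ on $\overline Z$ are globally generated.

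For $0\le k<m$, intersect $m-k-1$ general members of $|\cA|$ with $k$ general members of $|\cB|$. By Bertini's theorem, we get a smooth curve, possibly empty, that meets $\overline Z-Z$ in a finite set. Each component $B$ of this curve defines a chain over $\C(B)$, with $h(\tau_0)=\cA\cdot B$ and $h(\tau_N)=\cB\cdot B$. By Theorem~\ref{thm:curves},
\[\cA^{m-k-1}\cdot\cB^{k+1}\le C\theta^N\,\cA^{m-k}\cdot\cB^k.\]
Summing over $Z$ gives $\deg_{k+1}(N)\le C\theta^N\deg_k(N)$. Taking $N$th roots gives $\Theta_{k+1}\le\theta\,\Theta_k$.

If $f$ is a $(2,2,2,2)$-map, then $m=1$, and Thurston's pullback map is an automorphism of the hyperbolic plane~\cite[\S9]{DH}. So $\tau_0$ and $\tau_N$ are both local isometries from $W^{(N)}$ to $\cM$. Comparing areas shows that they have the same degree. Hence $\Theta_1=\Theta_0$.\qed

\subsection{Proof of Corollary~\ref{cor:heights}}
We use Siu's criterion~\cite[Theorem~2.2.15]{Laz}: if $\cA,\cB$ are nef $\Q$-divisors on a projective variety of dimension $s$, and $\cA^s>s\,\cA^{s-1}\cdot\cB$, then $\cA-\cB$ is big.

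\begin{lem}\label{lem:transfer}
Let $c>0$ be rational. Suppose that $h(\tau_N)\le c\,h(\tau_0)$ for all chains of length $N$ over function fields of complex curves. Then
\[h(\tau_N)\le(m+1)c\,h(\tau_0)+\mathcal O(1)\qquad\text{on }\cW^{(N)}(\overline\Q).\]
\end{lem}
\begin{proof}
We prove the inequality on each irreducible closed subvariety $V\subset\cW^{(N)}$ over $\overline\Q$, by induction on its dimension $s\le m$. The case $s=0$ is trivial.

Otherwise, take a smooth projective variety birational to $V$ on which $\tau_0$ and $\tau_N$ extend to morphisms, and define $\cA,\cB$ as above. Since $\tau_0$ is finite on $V$, we have $\cA^s>0$. Cutting by $s-1$ general members of $|\cA|$ gives $\cA^{s-1}\cdot\cB\le c\,\cA^s$. By Siu's criterion, $(m+1)c\,\cA-\cB$ is big, so a multiple of it is effective. The height attached to an effective divisor is bounded below outside its support. So the inequality holds on a dense open subset of $V$, and the induction hypothesis applies to the components of the complement.
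\end{proof}

By Theorem~\ref{thm:curves} and Lemma~\ref{lem:transfer}, there is $N_0$ such that chains of length $N_0$ over $\overline\Q$ satisfy
\[h(\tau_{N_0})\le\tfrac12h(\tau_0)+C.\]
For the same reason, shorter chains satisfy $h(\tau_N)\le Ch(\tau_0)+C$. Cutting a chain into blocks gives the inequality of the corollary.

For (1), consider the locus $\tau_N=\tau_0$ in $\cW^{(N)}$, which is defined over $\Q$. A chain in this locus can be repeated indefinitely. If the locus contained a curve, Theorem~\ref{thm:curves} would give $h(\tau_0)=0$ on that curve. Then $\tau_0$ would be constant on it, which is impossible since $\tau_0$ is finite. So the locus is finite and its points are algebraic. Repeating the chain and using the inequality over $\overline\Q$ gives $h(\tau_0)\le C$.

For (2), all sufficiently late terms of a backward orbit of an algebraic point have height at most $C+1$. By Northcott's theorem, only finitely many points of $\cM$ have degree at most $D$ and height at most $C+1$.\qed

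\begin{thebibliography}{BEKP09}

\bibitem[BR10]{BR} M. Baker and R. Rumely, \emph{Potential theory and dynamics on the Berkovich projective line}, Math. Surveys Monogr. 159, Amer. Math. Soc., 2010.

\bibitem[BDP24]{BDP} L. Bartholdi, D. Dudko and K. M. Pilgrim, \emph{Correspondences on Riemann surfaces: (non-uniform) hyperbolicity and graph attractors}, arXiv:2407.15548.

\bibitem[BIJL14]{BIJL} R. Benedetto, P. Ingram, R. Jones and A. Levy, \emph{Attracting cycles in $p$-adic dynamics and height bounds for postcritically finite maps}, Duke Math. J. 163 (2014).

\bibitem[BEKP09]{BEKP} X. Buff, A. Epstein, S. Koch and K. Pilgrim, \emph{On Thurston's pullback map}, in Complex dynamics, A K Peters, 2009, 561--583.

\bibitem[DM86]{DM} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. Inst. Hautes \'Etudes Sci. 63 (1986).

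\bibitem[DS06]{DS} T.-C. Dinh and N. Sibony, \emph{Distribution des valeurs de transformations m\'eromorphes et applications}, Comment. Math. Helv. 81 (2006).

\bibitem[DH93]{DH} A. Douady and J. H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993), 263--297.

\bibitem[FRL06]{FRL} C. Favre and J. Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. 335 (2006).

\bibitem[Ing18]{Ingram} P. Ingram, \emph{The critical height is a moduli height}, Duke Math. J. 167 (2018).

\bibitem[JX23]{JX} Z. Ji and J. Xie, \emph{Homoclinic orbits, multiplier spectrum and rigidity theorems in complex dynamics}, Forum Math. Pi 11 (2023).

\bibitem[Koc13]{Koch} S. Koch, \emph{Teichm\"uller theory and critically finite endomorphisms}, Adv. Math. 248 (2013).

\bibitem[Laz04]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

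\bibitem[McM87]{McM} C. McMullen, \emph{Families of rational maps and iterative root-finding algorithms}, Ann. of Math. 125 (1987).

\bibitem[PST12]{PST} C. Petsche, L. Szpiro and T. J. Tucker, \emph{A dynamical pairing between two rational maps}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem[Ram18]{Ram18} R. Ramadas, \emph{Hurwitz correspondences on compactifications of $\mathcal M_{0,N}$}, Adv. Math. 323 (2018); arXiv:1510.07277.

\bibitem[Ram20]{Ram20} R. Ramadas, \emph{Dynamical degrees of Hurwitz correspondences}, Ergodic Theory Dynam. Systems 40 (2020); arXiv:1602.02846.

\bibitem[Tru20]{Truong} T. T. Truong, \emph{Relative dynamical degrees of correspondences over a field of arbitrary characteristic}, J. Reine Angew. Math. 758 (2020); arXiv:1605.05049.

\bibitem[Zdu90]{Zdunik} A. Zdunik, \emph{Parabolic orbifolds and the dimension of the maximal measure for rational maps}, Invent. Math. 99 (1990).

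\end{thebibliography}
\end{document}
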